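# Mahler exponents of lacunary numbers

Claude

*Autonomous unpublished manuscript*

**Abstract.** The irrationality exponent of $\sum_j b^{-\lfloor c^j\rfloor}$ is known for $c>2$ from an explicit continued fraction, which is not available for $1<c<2$. We show that for every transcendental $c$ in the latter range the exponent is $2$. More strongly, Mahler's exponent $w_d$ equals $d$ in every degree $d$. The same holds for all lacunary series whose exponents have limiting ratios at most $2$ and satisfy no approximate linear recurrence. For arbitrary bounded ratios we show that such series are $S$-numbers.

## 1. Introduction

The numbers
$$\xi_{b,c}=\sum_{j\ge1}b^{-\lfloor c^j\rfloor}\qquad(b\ge2\text{ an integer},\ c>1)$$
are transcendental by Ridout's theorem [R]. When each exponent is at least twice the previous one, the continued fraction of such a series can be written down [Sh]. Bugeaud [Bu2], improving on [LSV], deduced that the irrationality exponent is then the upper limit of the ratios of consecutive exponents. For $1<c<2$ the truncations of the series are poor approximations, and this method does not apply. Special series, such as the one with Fibonacci exponents [PS], have been treated individually.

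Less is known in higher degree. Quantitative versions of the Roth–Ridout theorem show that these numbers are $S$- or $T$-numbers in Mahler's classification [Ba, AB], but do not decide between the two classes. See [Ng] for recent work in this direction. For an integer $c$, Mahler's method gives an $S$-number [Ni]. The exact values $w_d=d$ are known for almost all real numbers [Sp], for almost all points of the middle third Cantor set [KLW], and for special numbers such as $e$ [P].

In this paper we prove that
$$w_d(\xi_{b,c})=d\quad\text{for all } d\ge1,\qquad\text{if } 1<c<2 \text{ and } c \text{ is transcendental}.$$
We also prove that $\xi_{b,c}$ is an $S$-number for every transcendental $c>1$. In particular, we obtain explicit points of the Cantor set with $w_d=d$ for all $d$. For algebraic $c$ our result is weaker (Corollary 6.4).

We regard a block of consecutive terms as independent variables, as Corvaja and Zannier [CZ] do in their work on lacunary series. Each variable then gives a derivation, and we use these derivations successively to prove an essentially sharp zero estimate. The argument is related to Shidlovskii's lemma [Shi], and uses the convexity of heights of subspaces [G] and a Wronskian estimate of Dwork–Robba type [DR]. The return to real numbers follows Siegel's determinant method. We prove the forms of these tools that we need, and use neither Roth's theorem nor the Subspace Theorem.

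Section 2 contains the definitions. In Section 3 we introduce heights over a field of rational functions. Section 4 gives the zero estimate (Theorem 4.3), from which Section 5 produces independent approximating polynomials. The exponents for ratios at most $2$ are determined in Section 6 (Theorem 6.2), and arbitrary bounded ratios are treated in Section 7 (Theorem 7.2).

## 2. Lacunary numbers

### 2.1. Mahler's exponents

We follow [Bu1]. The height $H(P)$ of $P\in\mathbb Z[X]$ is the largest absolute value of its coefficients. For $\xi\in\mathbb R$, let $w_d(\xi)$ be the supremum of those $w$ for which
$$0<|P(\xi)|\le H(P)^{-w}$$
has infinitely many solutions $P\in\mathbb Z[X]$ of degree at most $d$. The irrationality exponent is $\mu(\xi)=w_1(\xi)+1$.

If $\xi$ is transcendental, then $w_d(\xi)\ge d$ by the pigeonhole principle. Such a $\xi$ is an *$S$-number* if $w_d(\xi)=O(d)$. It is a *$T$-number* if all $w_d(\xi)$ are finite but it is not an $S$-number.

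### 2.2. Nonrecurrent exponents

**Definition 2.1.** A *lacunary number* is a sum
$$\xi=\sum_{j\ge1}\zeta_j,\qquad \zeta_j=a_jb^{-r_j},$$
where $b\ge2$ is an integer, $(a_j)$ is a bounded sequence of nonzero integers, and $(r_j)$ is a nondecreasing sequence of positive integers with
$$1<\underline c:=\liminf r_{j+1}/r_j\le\overline c:=\limsup r_{j+1}/r_j<\infty .$$
For $\alpha\in\mathbb Z^m$, we say that $\xi$ *avoids* $\alpha$ if
$$|\alpha_1r_{j+1}+\dots+\alpha_mr_{j+m}|\to\infty\qquad(j\to\infty).$$
We call $\xi$ *nonrecurrent* if it avoids every nonzero $\alpha\in\mathbb Z^m$, for every $m$.

**Example 2.2.**

(1) If $r_{j+1}/r_j\to c$, then $\xi$ avoids every $\alpha$ with $\sum_i\alpha_ic^i\ne0$. Hence $\xi$ is nonrecurrent when $c$ is transcendental.

(2) If $r_j=\lfloor\sqrt j\,c^j\rfloor$, then $\xi$ is nonrecurrent for every $c>1$. Indeed, for $\alpha\neq0$ the sums $\sum_i\alpha_ic^ii^n$ $(0\le n<m)$ do not all vanish. Expansion in $1/j$ then gives $|\sum_i\alpha_ic^i\sqrt{j+i}\,|\gg j^{-m}$.

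### 2.3. Truncation

Fix $0<\eta<1$ and $m\ge2$. For a large real number $T$, let $j$ be the largest index with $b^{r_{j+1}}\le T^\eta$. Put
$$\rho(T)=\frac{(r_{j+1},\dots,r_{j+m})}{\log_bT},\quad \zeta=(\zeta_{j+1},\dots,\zeta_{j+m}),\quad \xi_0=\sum_{i\le j}\zeta_i,\quad \theta=\sum_{i=1}^m\zeta_{j+i}.$$
Implied constants below never depend on $T$. The numbers $\xi_0$ and $\theta$ are bounded, and for fixed $\alpha\in\mathbb Z^m$ we have
$$b^{r_j}\xi_0\in\mathbb Z,\qquad b^{r_j}\le T^\eta,\qquad |\xi-\xi_0-\theta|\ll T^{-\rho_m(T)},\qquad |\zeta^\alpha|\asymp T^{-\alpha\cdot\rho(T)}.\tag{2.1}$$
If $1<c_1\le\underline c$ and $\overline c\le c_2$, then every limit point of $\rho(T)$ as $T\to\infty$ lies in the compact set
$$\mathcal R(\eta,c_1,c_2)=\{\rho\in\mathbb R^m:\ \eta/c_2\le\rho_1\le\eta,\ \ c_1\le\rho_{i+1}/\rho_i\le c_2\ \ (1\le i<m)\}.$$

**Lemma 2.3.** *Let $A=\sum_{\alpha\in\mathcal A}A_\alpha z^\alpha$ be a fixed nonzero Laurent polynomial in $z_1,\dots,z_m$, with all $A_\alpha\in\mathbb Z\setminus\{0\}$.*

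(1) *If $\lambda\ge0$ and $\alpha\cdot\rho(T)\le\lambda$ for all $\alpha\in\mathcal A$, there is a positive integer $M\ll T^\lambda$ with $M\zeta^\alpha\in\mathbb Z$ for all $\alpha\in\mathcal A$.*

(2) *If $\xi$ avoids all nonzero differences of elements of $\mathcal A$, then $|A(\zeta)|\asymp\max_{\alpha\in\mathcal A}T^{-\alpha\cdot\rho(T)}$ for large $T$. In particular, $A(\zeta)\ne0$.*

*Proof.* (1) Take $M=b^{\lfloor\lambda\log_bT\rfloor}\prod_i|a_{j+i}|^C$, where $C$ is an integer bounding all $|\alpha_i|$.

(2) The largest term of $A(\zeta)$ exceeds each of the others by a factor tending to infinity. ∎

## 3. Heights

### 3.1. A product formula

In Sections 3–5 we fix real numbers $0<\rho_1<\dots<\rho_m$. They need not be linearly independent. Let $R=\mathbb Q[z_1^{\pm1},\dots,z_m^{\pm1}]$, let $K$ be its field of fractions, and put
$$F=z_1+\dots+z_m.$$
For nonzero $A=\sum A_\alpha z^\alpha\in R$, set
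$$|A|_0=\max_{A_\alpha\ne0}e^{\alpha\cdot\rho},\qquad |A|_\infty=\max_{A_\alpha\ne0}e^{-\alpha\cdot\rho}.$$
These are Gauss norms, so they extend to nonarchimedean absolute values on $K$ that are trivial on $\mathbb Q$. The first models the denominator of $A(\zeta)$, and the second models its size.

We have $|A|_0|A|_\infty\ge1$, with equality for the units of $R$. For each prime $p$ of the factorial ring $R$, taken up to units, put
$$|A|_p=(|p|_0|p|_\infty)^{-\operatorname{ord}_pA}.$$
As $v$ runs over $0$, $\infty$ and the primes $p$, we obtain the product formula $\prod_v|A|_v=1$ for $A\in K^\times$.

### 3.2. Heights of subspaces

A norm $\|x\|=\max_t\nu_t|x_t|_v$ on $K^n$, with weights $\nu_t>0$, induces the norm $\|\omega\|=\max_I|\omega_I|_v\prod_{t\in I}\nu_t$ on each exterior power. It satisfies $\|\omega\wedge x\|\le\|\omega\|\,\|x\|$.

**Lemma 3.1.** *Let $W_-\subset W\subset K^n$ be subspaces with $\dim W=k$. There are a basis $y_1,\dots,y_k$ of $W$, beginning with a basis of $W_-$, and a set $I$ of $k$ coordinates such that*
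$$\|y_1\wedge\dots\wedge y_k\|=\prod_j\|y_j\|,\qquad \|x\|=\max_{t\in I}\nu_t|x_t|_v\quad(x\in W).$$

*Proof.* Choose a nonzero $y_1\in W$, taking it in $W_-$ if $W_-\neq0$. Choose a coordinate $t_1$ at which its norm is attained. Continue with the intersections of $W_-$ and $W$ with $\{x_{t_1}=0\}$, and let $I=\{t_1,\dots,t_k\}$.

The minor of the $y_j$ on $I$ is triangular, which gives the first equality. For the second, write $x=ay_1+x'$ with $x'_{t_1}=0$. Then $\|ay_1\|=\nu_{t_1}|x_{t_1}|_v$, and we apply induction to $x'$. ∎

Fix $d\ge1$, and let $E$ be the space of polynomials $P=\sum_{t=0}^dP_tX^t$ over $K$. Write $[P]_v=\max_t|P_t|_v$. Put $\|P\|_v=[P]_v$ for $v\ne\infty$, and
$$\|P\|_\infty=\max\bigl(e^d|P(F)|_\infty,\ e^{-1}|P_1|_\infty,\ \dots,\ e^{-1}|P_d|_\infty\bigr).$$
This is a weighted norm in the coordinates $(P(F),P_1,\dots,P_d)$.

**Definition 3.2.** For a subspace $W\subset E$, let $\omega$ be the exterior product of a basis. Put
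$$h(W)=\sum_v\log\|\omega\|_v,\qquad h^{\rm st}(W)=\sum_v\log[\omega]_v.$$
Both heights are independent of the basis, by the product formula.

**Lemma 3.3.**

(1) *$h(0)=h(E)=0$, and $h(W)\ge h^{\rm st}(W)-\dim W$.*

(2) *$h^{\rm st}(W)\ge0$. If $\gamma\neq0$ is a quotient of two Plücker coordinates of $W$, then $h^{\rm st}(W)\ge-\log|\gamma|_0$.*

(3) *For $1\le k\le d$, the space $E_k$ of polynomials of degree less than $k$ has $h(E_k)>0$.*

*Proof.* (1) The change from $(P_0,\dots,P_d)$ to $(P(F),P_1,\dots,P_d)$ is unipotent and triangular, with entries of $|\cdot|_\infty$-value at most $1$. It therefore preserves the unweighted norm at $\infty$ on each exterior power. The weights have product $1$, and each is at least $e^{-1}$.

(2) Scale $\omega$ so that one coordinate is $1$. In the second assertion, arrange that another coordinate is $\gamma^{-1}$.

(3) The minor on the coordinates $P(F),P_1,\dots,P_{k-1}$ gives $h(E_k)\ge d-k+1$. ∎

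## 4. Derivations and the zero estimate

### 4.1. Derivations

Let $D_i=z_i\,\partial/\partial z_i$. For $A\in K$ and $v\in\{0,\infty\}$ we have $|D_iA|_v\le|A|_v$. For $P\in K[X]$, define
$$\nabla_iP=\sum_t(D_iP_t)X^t+z_iP',$$
where the prime denotes $d/dX$. Then
$$\nabla_i(AP)=A\nabla_iP+(D_iA)P\quad(A\in K),\qquad(\nabla_iP)(F)=D_i\bigl(P(F)\bigr).\tag{4.1}$$
Hence, for every subspace $W\subset E$, the map $W\to E/W$ induced by $\nabla_i$ is $K$-linear. We write $\operatorname{dist}_v(P,W)=\inf_{Q\in W}\|P-Q\|_v$.

**Lemma 4.1.** *Suppose that the map $W\to E/W$ induced by $\nabla_i$ has rank $l\ge1$. Let $W_-$ be its kernel, and let $W_+=W+\nabla_iW$. If $\operatorname{dist}_0(\nabla_iP,W)\le e^\sigma\|P\|_0$ for all $P\in W$, then*
$$h(W_+)+h(W_-)-2h(W)\le l\sigma.$$

*Proof.* We first show that
$$\operatorname{dist}_v(\nabla_iP,W)\le\|P\|_v\qquad(P\in W,\ v\ne0).$$
For $v=\infty$, this follows from (4.1) and $|z_i|_\infty<1$. For $v=p$, both sides are homogeneous in $P$, so we may assume that $\min_t\operatorname{ord}_pP_t=0$. The coefficients of $\nabla_iP$ then lie in the local ring $R_{(p)}$, because $D_i$ preserves that ring.

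Let $\omega_-$ be the exterior product of a basis of $W_-$, and complete this basis to one of $W$ by $y_1,\dots,y_l$. Put
$$\omega=\omega_-\wedge y_1\wedge\dots\wedge y_l,\qquad\omega_+=\omega\wedge\nabla_iy_1\wedge\dots\wedge\nabla_iy_l.$$
The quotient $\|\omega_+\|_v\|\omega_-\|_v/\|\omega\|_v^2$ is independent of the choice of basis. Computing it with the basis of Lemma 3.1 for the place $v$, we see that it is at most
$$\prod_{j=1}^l\frac{\operatorname{dist}_v(\nabla_iy_j,W)}{\|y_j\|_v}.$$
This is at most $e^{l\sigma}$ for $v=0$, and at most $1$ otherwise. Now take logarithms and sum over $v$. ∎

### 4.2. Stable subspaces

**Lemma 4.2.** *Let $W\subset E$ have dimension $k$, where $1\le k\le d$, and suppose that $\nabla_iW\subset W$. Then:*

(1) *$\operatorname{dist}_0(P',W)\le e^{-2\rho_i}\|P\|_0$ for all $P\in W$;*

(2) *either $W=E_k$ or $h^{\rm st}(W)\ge\rho_i$.*

*Proof.* Write $z=z_i$ and $|\cdot|=|\cdot|_0$. Let $K'=\ker D_i$ be the field generated by the other variables.

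*Step 1: descent to $K'$.* Since $\nabla_i(X-z)=0$, the operator $\nabla_i$ acts by $D_i$ on the coordinates with respect to the basis $(X-z)^t$. Take the reduced echelon basis of $W$ in these coordinates. Its images under $\nabla_i$ lie in $W$ and have zero pivot coordinates, so they vanish. Thus $W$ has a basis
$$G_1(X-z),\ \dots,\ G_k(X-z),\qquad G_j=\sum_sg_{js}Y^s\in K'[Y].$$

For nonzero $G=\sum g_sY^s\in K'[Y]$, put
$$N(G)=|G(-z)|=\max_s|g_s|e^{s\rho_i},$$
and let $s(G)$ be the largest index attaining this maximum. We may assume that the indices $s_j=s(G_j)$ are distinct. To arrange this, choose $G_1$, pass to the subspace on which the coefficient of $Y^{s_1}$ vanishes, and repeat.

*Step 2: the Wronskian.* The coefficient of $X^t$ in $G_j(X-z)$ is $G_j^{(t)}(-z)/t!$, whose absolute value is at most $N(G_j)e^{-t\rho_i}$. Therefore the Plücker coordinates of $W$ satisfy
$$|\omega_I|\le\Bigl(\prod_jN(G_j)\Bigr)\exp\Bigl(-\rho_i\sum_{t\in I}t\Bigr).\tag{4.2}$$
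We claim that equality holds for $I=\{0,\dots,k-1\}$. Up to a nonzero rational factor, this coordinate is the value at $Y=-z$ of
$$\operatorname{Wr}(G_1,\dots,G_k)=\sum_{u_1,\dots,u_k}\Bigl(\prod_jg_{ju_j}\Bigr)\prod_{j<j'}(u_{j'}-u_j)\;Y^{\sum_ju_j-\binom k2}.$$
Consider the terms with $\sum u_j=\sum s_j$. The term $u=s$ has a nonzero Vandermonde factor. Every other such term has $u_j>s_j$ for some $j$, and so is strictly smaller. This coefficient of the Wronskian attains the bound (4.2), which proves the claim.

*Step 3: conclusion.* By Cramer's rule, $W$ has a basis
$$Q_l=X^l+\sum_{t=k}^d\gamma_{lt}X^t\quad(0\le l<k),\qquad|\gamma_{lt}|\le e^{-(t-l)\rho_i}.$$
Each $\gamma_{lt}$ is, up to sign, a quotient of Plücker coordinates. Hence (2) follows from Lemma 3.3 (2).

Put $\gamma_{l,d+1}=0$, and omit the terms with index $l-1$ when $l=0$. Then
$$Q_l'-lQ_{l-1}-k\gamma_{lk}Q_{k-1}=\sum_{t=k}^d\bigl((t+1)\gamma_{l,t+1}-l\gamma_{l-1,t}-k\gamma_{lk}\gamma_{k-1,t}\bigr)X^t.$$
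Each coefficient on the right has absolute value at most $e^{-(t-l+1)\rho_i}\le e^{-2\rho_i}$. Since $P=\sum_{l<k}P_lQ_l$ for $P\in W$, assertion (1) follows. ∎

### 4.3. The zero estimate

The factor $2$ in Lemma 4.2 (1) is the source of the threshold $c=2$.

**Theorem 4.3.** *Suppose that $\rho_{i+1}\le2\rho_i$ for all $i<m$, and that $\rho_m\ge d+1$. Then every subspace $W\subset E$ of dimension $k$ satisfies*
$$h(W)\ge-\tfrac12\rho_1\,k(d+1-k).$$

*Proof.* Fix $\delta>\rho_1/2$, and put $\Phi(W)=h(W)+\delta k(d+1-k)$. It suffices to show that $\Phi\ge0$. By Lemma 3.3, $\Phi$ is bounded below. If $\inf\Phi<0$, choose $W$ with
$$\Phi(W)<0,\qquad\Phi(W)<\inf\Phi+\delta-\rho_1/2.$$
Then $1\le k\le d$ and $h(W)<0$.

**Claim.** *The space $W$ is stable under every $\nabla_i$.*

Otherwise, let $i$ be the least index for which stability fails, and take $l$ and $W_\pm$ as in Lemma 4.1. Since $\dim W_\pm=k\pm l$, we have
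$$
\begin{aligned}
h(W_+)+h(W_-)-2h(W)&=\Phi(W_+)+\Phi(W_-)-2\Phi(W)+2\delta l^2\\
&>\rho_1+2\delta(l^2-1)\ \ge\ l\rho_1 .
\end{aligned}
$$
If $i=1$, Lemma 4.1 applies with $\sigma=\rho_1$. If $i>1$, then $W$ is stable under $\nabla_{i-1}$, and Lemma 4.2 (1) gives
$$\operatorname{dist}_0(\nabla_iP,W)\le\max\bigl(1,e^{\rho_i-2\rho_{i-1}}\bigr)\|P\|_0=\|P\|_0\qquad(P\in W).$$
So Lemma 4.1 applies with $\sigma=0$. Both cases contradict the preceding inequality, and the claim follows.

Now apply Lemma 4.2 (2) with $i=m$. Either $W=E_k$, or $h(W)\ge\rho_m-k$. In both cases $h(W)>0$, a contradiction. ∎

## 5. Approximating polynomials

We call $\alpha\cdot\rho$ the *weight* of the monomial $z^\alpha$. Say that $z^\alpha$ is *$L$-bounded* if $|\alpha_2|,\dots,|\alpha_m|\le L$, and put $B_L=(2L+1)^{m-1}$. Fixing $\alpha_2,\dots,\alpha_m$ and letting $\alpha_1$ vary, we see that the number of $L$-bounded monomials with weight in an interval of length $\ell$ lies between
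$$(\ell/\rho_1-1)B_L\quad\text{and}\quad(\ell/\rho_1+1)B_L.\tag{5.1}$$

**Proposition 5.1.** *Assume the hypotheses of Theorem 4.3, and put $\tau=(d+2)^2\rho_1$. There are $K$-linearly independent $P^{(0)},\dots,P^{(d)}\in E$, with coefficients in $\mathbb Z[z_1^{\pm1},\dots,z_m^{\pm1}]$, such that:*

(1) *all monomials in their coefficients have weight in $[-1-\tau,0]$;*

(2) *all monomials in each $P^{(l)}(F)$ have weight at least $d-\tau$.*

*Proof.* Let $V$ be the $\mathbb Q$-space of all $P\in E\cap R[X]$ satisfying (1) and (2). Suppose that its $K$-span $W$ has dimension at most $d$.

A nonzero $P\in V$ has $\|P\|_v\le1$ for all $v\ne\infty$. Theorem 4.3, applied to the line $KP$, therefore gives
$$-\kappa\le\log\|P\|_\infty\le\tau,\qquad\kappa=d\rho_1/2.\tag{5.2}$$

Let $V_L\subset V$ consist of the polynomials whose coefficients involve only $L$-bounded monomials. For such $P$, the monomials of $P(F)$ are $(L+d)$-bounded. Given (1), condition (2) says that the terms of $P(F)$ with weight in $[-1-\tau,d-\tau)$ vanish. By (5.1),
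$$\dim V_L\ge(d+1)\Bigl(\frac{1+\tau}{\rho_1}-1\Bigr)B_L-\Bigl(\frac{d+1}{\rho_1}+1\Bigr)B_{L+d}.$$

For an upper bound, apply Lemma 3.1 to $W$ at $\infty$. On $W$, the norm is computed by at most $d$ of the coordinates $P(F),P_1,\dots,P_d$. In each of these coordinates, retain only the monomials whose weighted absolute value lies in $[e^{-\kappa},e^\tau]$. If all retained terms of $P\in V_L$ vanish, then $\|P\|_\infty<e^{-\kappa}$, so $P=0$ by (5.2). Thus
$$\dim V_L\le d\Bigl(\frac{\tau+\kappa}{\rho_1}+1\Bigr)B_{L+d}.$$

Divide both estimates by $B_L$ and let $L\to\infty$. We get
$$\tau\le d\kappa+(2d+2)\rho_1=(d^2/2+2d+2)\rho_1,$$
contrary to the definition of $\tau$. Hence $V$ spans $E$. Choose a basis of $E$ in $V$ and clear its rational denominators. ∎

## 6. Ratios at most two

### 6.1. The main theorem

We first prove a uniform statement, which involves only finitely many recurrences.

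**Proposition 6.1.** *Let $d\ge1$, $\varepsilon>0$ and $1<c_1<2$. There are $m\geq2$ and a finite set $\mathcal K\subset\mathbb Z^m\setminus\{0\}$ with the following property. If a lacunary number $\xi$ satisfies $c_1\le\underline c\le\overline c\le2$ and avoids every element of $\mathcal K$, then*
$$|P(\xi)|\le H(P)^{-d-\varepsilon}\tag{6.1}$$
*has only finitely many nonzero solutions $P\in\mathbb Z[X]$ of degree at most $d$.*

*Proof.* *Step 1: choice of $\mathcal K$.* Put
$$\delta=\frac{\varepsilon}{d+1+\varepsilon},\qquad\eta=\frac{\delta}{(d+2)^3},\qquad\sigma=\bigl((d+2)^2+2\bigr)\eta.$$
Then $(1-\delta)(d+\varepsilon)=d+\delta$ and $d(\eta+\sigma)<\delta$. Choose $m$ so that $\rho_m\ge d+3$ throughout $\mathcal R=\mathcal R(\eta,c_1,2)$.

For each $\rho\in\mathcal R$, take polynomials $P^{(l)}$ as in Proposition 5.1. Let $\Delta_\rho\ne0$ be the determinant of their coefficients. Choose an open neighbourhood $U_\rho\subset\mathbb R^m$ of $\rho$ such that
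$$|\alpha\cdot(\rho'-\rho)|<\eta\qquad(\rho'\in U_\rho)$$
for all monomials $z^\alpha$ occurring in the coefficients of the $P^{(l)}$ or in the $P^{(l)}(F)$.

Finitely many $U_\rho$ cover $\mathcal R$. Let $\mathcal K$ consist of the nonzero differences of exponent vectors occurring in the corresponding $\Delta_\rho$.

*Step 2: specialization.* Let $P$ be a solution of (6.1) of large height. Define $T$ by $H(P)=T^{1-\delta}$, and use the notation of Section 2.3. For large $T$ we have $\rho_m(T)\ge d+2$, and $\rho(T)$ belongs to one of the finitely many chosen sets $U_\rho$.

Substitute $z=\zeta$ in the corresponding $P^{(l)}$, and clear denominators by Lemma 2.3 (1) with $\lambda=\eta$. Since $F(\zeta)=\theta$, we obtain $S_0,\dots,S_d\in\mathbb Z[X]$ of degree at most $d$ with
$$H(S_l)\ll T^{1+\sigma},\qquad|S_l(\theta)|\ll T^{-d+\sigma}.\tag{6.2}$$
They are linearly independent, because $\Delta_\rho(\zeta)\ne0$ by Lemma 2.3 (2).

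The polynomial $P^*(X)=b^{dr_j}P(X+\xi_0)$ is nonzero and has integer coefficients. By (2.1) and (6.1),
$$H(P^*)\ll T^{1-\delta+d\eta},\qquad|P^*(\theta)|\ll T^{d\eta}\bigl(T^{-d-\delta}+T\cdot T^{-d-2}\bigr)\ll T^{-d-\delta+d\eta}.\tag{6.3}$$

*Step 3: the determinant.* The polynomial $P^*$ and some $d$ of the $S_l$ are linearly independent. The determinant of their coefficients is thus a nonzero integer. It is unchanged when the column of constant terms is replaced by the column of values at $\theta$. Expanding along this column and using (6.2) and (6.3), we obtain
$$
\begin{aligned}
1&\ll T^{-d-\delta+d\eta}\,T^{d(1+\sigma)}+T^{-d+\sigma}\,T^{1-\delta+d\eta}\,T^{(d-1)(1+\sigma)}\\
&=2T^{-\delta+d(\eta+\sigma)} .
\end{aligned}
$$
The exponent is negative, so $T$ is bounded. ∎

**Theorem 6.2.** *Every nonrecurrent lacunary number $\xi$ with $\overline c\le2$ is transcendental, and*
$$w_d(\xi)=d\qquad\text{for all }d\ge1.$$

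*Proof.* Proposition 6.1 applies for every $d$ and $\varepsilon$. If $\xi$ were algebraic, the integer multiples of its minimal polynomial would give infinitely many solutions of (6.1). So $\xi$ is transcendental, and $d\le w_d(\xi)\le d+\varepsilon$. ∎

### 6.2. Consequences and examples

**Corollary 6.3.** *Let $c>1$ be transcendental. Then $\mu(\xi_{b,c})=\max(2,c)$. If $c<2$, then $w_d(\xi_{b,c})=d$ for all $d$.*

*Proof.* For $c<2$, apply Theorem 6.2 and Example 2.2 (1). The case $c>2$ is due to Bugeaud [Bu2], who proved that $\mu(\sum b^{-r_j})=\limsup r_{j+1}/r_j$ whenever $r_{j+1}\ge2r_j$ for all large $j$. ∎

**Corollary 6.4.** *Fix $d\ge1$, $\varepsilon>0$ and $1<c_1<2$. For all but finitely many $c\in[c_1,2]$, every lacunary number with $r_{j+1}/r_j\to c$ satisfies $w_d(\xi)\le d+\varepsilon$.*

*Proof.* In Proposition 6.1, exclude the roots of the finitely many polynomials $\sum_i\alpha_ix^i$ with $\alpha\in\mathcal K$. ∎

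**Example 6.5.** The number
$$2\sum_{j\ge1}3^{-\lfloor(\pi/2)^j\rfloor}$$
lies in the middle third Cantor set and has $w_d=d$ for every $d$.

**Remark 6.6.** Neither hypothesis of Theorem 6.2 can be omitted.

1. If $\overline c>2$, the truncations of the series give $w_1(\xi)\ge\overline c-1>1$.

2. Let $a_j=1$, and let $(r_j)$ enumerate the numbers $2\cdot4^n$, $3\cdot4^n$, $4\cdot4^n$ for $n\geq0$. Then $\overline c=2$. With $B=b^{4^n}$ we have
$$B^{-2}+B^{-3}+B^{-4}=\frac1{B(B-1)}+O(B^{-5}).$$
The earlier terms have common denominator $B$, and the later terms sum to $O(B^{-8})$. Hence $\mu(\xi)\ge5/2$.

## 7. Arbitrary bounded ratios

### 7.1. An auxiliary polynomial

For larger ratios we replace Theorem 4.3 by a cruder estimate, obtained from resultants.

**Lemma 7.1.** *Let $D\ge1$ be an integer and let $c>1$. Suppose that*
$$\rho_1\le1/(D+3),\qquad \rho_{i+1}\le c\rho_i\quad(i<m),\qquad \rho_m>1.$$
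*There is a polynomial $Q\in\mathbb Z[z_1^{\pm1},\dots,z_m^{\pm1}][X]$ of degree at most $D$, whose coefficients involve only weights in $[-1,0]$, such that*
$$|Q(F)|_\infty=e^{-\beta},\qquad D-1\le\beta\le(c+2)D+1.$$

*Proof.* Use $L$-bounded monomials of weight in $[-1,0]$ for the coefficients of $Q$. Require that the terms of $Q(F)$ of weight in $[-1,D-1)$ vanish. By (5.1), there are at least $(D+1)(1/\rho_1-1)B_L$ unknowns and at most $(D/\rho_1+1)B_{L+D}$ equations. Since $1/\rho_1>D+2$, there is a nonzero solution for large $L$. It satisfies $|Q(F)|_\infty\le e^{1-D}$.

For nonzero $G\in K[X]$, put
$$n(G)=h^{\rm st}(KG)\ge0,\qquad u(G)=\log\frac{[G]_\infty}{|G(F)|_\infty}\in[0,\infty].$$
By Gauss's lemma, both functions are additive on products, and both vanish on $K^\times$. Moreover $n(Q)\le1$.

Let $G\in R[X]$ be a primitive irreducible factor of $Q$, of degree $g\ge1$. Then
$$n(G)=\log[G]_0+\log[G]_\infty\le1<\rho_m.$$
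Take the least $i$ with $\rho_i>n(G)$, so that $\rho_i\le c\,n(G)+\rho_1$. By Lemma 4.2 (2), the line $KG$ is not stable under $\nabla_i$. As $\deg\nabla_iG\le g$, the polynomials $G$ and $\nabla_iG$ are coprime.

Their $2g\times2g$ Sylvester determinant $S$ is therefore a nonzero element of $R$. We have
$$|S|_0\le[G]_0^{2g}e^{g\rho_i},\qquad|S|_\infty\le[G]_\infty^{2g-1}|G(F)|_\infty.$$
For the second bound, replace the column of constant terms by the values at $F$ and use (4.1). Since $|S|_0|S|_\infty\ge1$, it follows that
$$u(G)\le2g\,n(G)+g\rho_i\le g\bigl((c+2)n(G)+\rho_1\bigr).$$
Summing over the factors of $Q$ gives $u(Q)\le(c+2)D+1$. Finally $[Q]_\infty\ge1$, so $\beta\le u(Q)$. ∎

### 7.2. Mahler's classification

**Theorem 7.2.** *Every nonrecurrent lacunary number $\xi$ is an $S$-number, and*
$$w_d(\xi)\le(12\,\overline c+42)\,d\qquad(d\ge1).$$
*In particular, $\xi_{b,c}$ is an $S$-number for every transcendental $c>1$.*

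*Proof.* Put $c=\overline c$, $w=(12c+42)d$, $D=4d$ and $\eta=1/(D+3)$. Choose $m$ so that $\rho_m\ge(c+3)D+3$ on $\mathcal R(\eta,\underline c,c)$.

**Claim.** *For large $H$, every nonconstant irreducible $P\in\mathbb Z[X]$ of degree at most $d$ and height at most $H$ satisfies $|P(\xi)|\gg H^{-w}$.*

Suppose instead that $|P(\xi)|=o(H^{-w})$ along a sequence of pairs $(P,H)$ with $H\to\infty$. Put $T=H^3$. After passing to a subsequence, $\rho(T)$ converges to a point $\rho\in\mathcal R(\eta,\underline c,c)$. Take $Q$ and $\beta$ from Lemma 7.1 for this $\rho$.

By Lemma 2.3, there is a positive integer $M=T^{o(1)}$ with $MQ(\zeta,X)\in\mathbb Z[X]$, and
$$|Q(\zeta,\theta)|=T^{-\beta+o(1)}.$$
Replacing $\theta$ by $\xi-\xi_0$ changes this value by at most $T^{1-\rho_m+o(1)}$, which is negligible. Since $D\eta<1$, the integer polynomial
$$Q^*(X)=Mb^{Dr_j}Q(\zeta,X-\xi_0)$$
satisfies, for large $T$,
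$$H(Q^*)\le T^2,\qquad T^{-(c+3)D}\le|Q^*(\xi)|\le T^{2-D}.$$

We use Gelfond's inequality [Bu1], which states that $H(P_1P_2)\asymp H(P_1)H(P_2)$ for polynomials of bounded degree. If $P$ divides $Q^*$, the cofactor has height $O(T^2)$. Hence
$$|P(\xi)|\gg T^{-(c+3)D-2}\ge H^{-w}.$$
Otherwise the resultant of $P$ and $Q^*$ is a nonzero integer. Expanding it along the column of values at $\xi$ gives
$$1\ll|P(\xi)|H^{D-1}T^{2d}+|Q^*(\xi)|H^DT^{2d-2}\le|P(\xi)|H^{10d}+H^{-2d},$$
so that $|P(\xi)|\gg H^{-10d}$. Both cases contradict our assumption, which proves the claim.

The claim, for all $d$, shows that $\xi$ is transcendental. By Gelfond's inequality, the bound $|P(\xi)|\gg H(P)^{-w}$ extends from irreducible polynomials to all nonzero integer polynomials of degree at most $d$. ∎

### 7.3. Concluding remarks

Two questions remain open. First, for an individual algebraic $c\in(1,2)$, such as $c=3/2$, we have not determined the exponents of $\xi_{b,c}$. Our method gives only Corollary 6.4 there, and Remark 6.6 shows that relations among the $r_j$ can change the answer.

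Second, for transcendental $c>2$ we have determined the Mahler class but not all the exponents. In that range one has $w_d(\xi_{b,c})\ge\max(d,c-1)$. Does equality hold for every $d$?

## References

[AB] B. Adamczewski, Y. Bugeaud, Mesures de transcendance et aspects quantitatifs de la méthode de Thue–Siegel–Roth–Schmidt, *Proc. London Math. Soc.* **101** (2010), 1–26.

[Ba] A. Baker, On Mahler's classification of transcendental numbers, *Acta Math.* **111** (1964), 97–120.

[Bu1] Y. Bugeaud, *Approximation by Algebraic Numbers*, Cambridge University Press, 2004.

[Bu2] Y. Bugeaud, Diophantine approximation and Cantor sets, *Math. Ann.* **341** (2008), 677–684.

[CZ] P. Corvaja, U. Zannier, Some new applications of the Subspace Theorem, *Compositio Math.* **131** (2002), 319–340.

[DR] B. Dwork, P. Robba, Effective $p$-adic bounds for solutions of homogeneous linear differential equations, *Trans. Amer. Math. Soc.* **259** (1980), 559–577.

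[G] D. Grayson, Reduction theory using semistability, *Comment. Math. Helv.* **59** (1984), 600–634.

[KLW] D. Kleinbock, E. Lindenstrauss, B. Weiss, On fractal measures and Diophantine approximation, *Selecta Math.* **10** (2004), 479–523.

[LSV] J. Levesley, C. Salp, S. Velani, On a problem of K. Mahler: Diophantine approximation and Cantor sets, *Math. Ann.* **338** (2007), 97–118.

[Ng] Q.-K. Nguyen, Transcendence and measures via the refined Diophantine exponent, arXiv:2605.30606.

[Ni] K. Nishioka, *Mahler Functions and Transcendence*, Lecture Notes in Math. 1631, Springer, 1996.

[P] J. Popken, Zur Transzendenz von $e$, *Math. Z.* **29** (1929), 525–541.

[PS] A. J. van der Poorten, J. Shallit, A specialised continued fraction, *Canad. J. Math.* **45** (1993), 1067–1079.

[R] D. Ridout, Rational approximations to algebraic numbers, *Mathematika* **4** (1957), 125–131.

[Sh] J. Shallit, Simple continued fractions for some irrational numbers II, *J. Number Theory* **14** (1982), 228–231.

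[Shi] A. B. Shidlovskii, *Transcendental Numbers*, de Gruyter, 1989.

[Sp] V. G. Sprindžuk, *Mahler's Problem in Metric Number Theory*, American Mathematical Society, 1969.
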